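\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1.04in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\diag}{diag}

\title{The Price of Limited Memory in Smooth Strongly Convex Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Limited-memory quasi-Newton methods aim to escape ill-conditioning without storing a $d\times d$ matrix. We prove that no deterministic method fully achieves this aim. We consider smooth strongly convex functions with condition number $\kappa$ and a Lipschitz Hessian, and an oracle that returns exact values, gradients and Hessian-vector products. For polynomially bounded $\kappa$, constant accuracy is reached in $\widetilde O(d)$ calls with $\widetilde O(d^2)$ bits of memory. We show that every deterministic method with $M$ bits needs $\widetilde\Omega(\min\{(\kappa d^2/M)^{1/3},\,d^2/\sqrt M\})$ calls, whenever this quantity exceeds $d$. Nearly quadratic memory is therefore necessary for nearly optimal complexity. For randomized methods we prove the same bound with $(d^2/M)^{4/3}$ as the second term. This gives a sharp threshold: with nearly linear memory, $d^{1+o(1)}$ calls suffice if and only if $\kappa\le d^{2+o(1)}$, which is the range where Nesterov's method already achieves it. Superlinear lower bounds under a memory constraint were known for nonsmooth functions, and Marsden, Sharan, Sidford and Valiant posed the smooth case as an open problem. Our proof combines a determinant inequality for adaptive matrix-vector products, which fails with probability small enough for a union bound over all memory states, with a smooth chain that advances only at approximate null vectors of a random matrix.
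\end{abstract}

\section{Introduction}

We study the problem
\begin{equation}\label{eq:problem}
\min_{x\in\R^d} f(x),
\end{equation}
where $f$ is smooth and strongly convex with condition number $\kappa$. Nesterov's accelerated method stores a few vectors and spends $O(\sqrt\kappa)$ gradients to reduce the error by a constant factor \cite{Nes04}. Methods that store a $d\times d$ matrix can do much better when $\kappa$ is large. Cutting-plane methods need only $O(d\ln(d\kappa))$ gradients \cite{BZJ23b}, and quasi-Newton methods converge superlinearly near the solution, at explicit rates \cite{RN21,JM23}.

Limited-memory quasi-Newton methods seek the speed of the second group at the storage cost of the first. L-BFGS keeps $\tau\ll d$ curvature pairs \cite{LN89}, and displacement aggregation folds discarded pairs into those that remain \cite{BCZ22}. Gao, Mokhtari and Koppel \cite{GMK23} combined aggregation with greedy updates in their LG-BFGS method and asked how the memory size affects the convergence rate. They obtained a local superlinear rate that deteriorates as $\tau$ decreases, under an assumption on the Hessian approximation errors along the run. A result about one method cannot tell us whether a better method would avoid the deterioration. That requires a lower bound for all methods with a given amount of memory.

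Such bounds exist for nonsmooth convex functions, beginning with Marsden, Sharan, Sidford and Valiant \cite{MSSV22}. Their proofs rely on the oracle returning a single subgradient at a kink. Section~6 of \cite{MSSV22} explains that standard smoothing does not apply, and asks for an extension to smooth functions in order to understand the memory needs of quasi-Newton and interior-point methods. This leads to the following questions:
\begin{quote}
\textit{Can a method with far fewer than $d^2$ bits of memory match the oracle complexity of full-memory methods on smooth strongly convex functions? If not, how does its cost grow as the memory shrinks?}
\end{quote}

\noindent\textbf{Contributions.} We answer the first question negatively for deterministic methods with any polynomially subquadratic memory, and for randomized methods with up to $d^{5/4-\delta}$ bits. For the second we give explicit lower bounds. Up to logarithmic factors, and whenever the bounds exceed $d$, a method with $M$ bits needs
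\[
\min\Big\{\Big(\frac{\kappa d^2}{M}\Big)^{1/3},\ \frac{d^2}{\sqrt M}\Big\}
\quad\text{or}\quad
\min\Big\{\Big(\frac{\kappa d^2}{M}\Big)^{1/3},\ \Big(\frac{d^2}{M}\Big)^{4/3}\Big\}
\]
oracle calls, in the deterministic and the randomized case respectively (Theorems~\ref{thm:det} and~\ref{thm:rand}). The hard functions are infinitely differentiable and satisfy the smoothness and convexity assumptions of \cite{GMK23} with constants polynomial in $d$. The oracle is exact and includes Hessian-vector products. We place no restriction on where a method queries, what it stores, or how much it computes between calls. To our knowledge, these are the first lower bounds for polynomially conditioned smooth convex minimization that exceed the dimension by a polynomial factor. They also show that $\kappa\approx d^2$ is exactly where nearly linear memory stops being enough. The proofs are given in the appendix.

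\smallskip
\noindent\textbf{Related Work.} Woodworth and Srebro \cite{WS19} raised the trade-off between memory and queries for Lipschitz convex functions. In that setting, Marsden et al.\ \cite{MSSV22} proved a randomized bound of $\widetilde\Omega((d^2/M)^{4/3})$, Blanchard, Zhang and Jaillet \cite{BZJ23a} a deterministic bound of $\widetilde\Omega(d^{5/3}/M^{1/3})$, and Chen and Peng \cite{CP23} a randomized bound that reaches nearly quadratic memory. Menart, Nikolov and Shamir \cite{MNS26} improved all three. Yu and Blanchard \cite{YB26} treat feasibility problems at high accuracy. We take from \cite{MSSV22} the plan of combining a random wall with a chain and restarting the analysis from the memory state in each time window. We take from \cite{BZJ23a,MNS26} the adaptive choice of the chain and the need to control what it leaks about the wall. Our chain modifies Nesterov's \cite{Nes04} with dead zones, in the spirit of \cite{WS16}.

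For lower bounds on matrix-vector products without a memory constraint, see \cite{SER18,BHSW20,BN23,DEM26,Sha26,ZWZ26}. Our application needs a bound that holds for nearly $d$ products and fails with probability as small as $e^{-\widetilde\Omega(d^2)}$, and we prove one from first principles. Geometrically spaced spectra are known to be hard for the Lanczos method in finite precision \cite{MMS18}. Our Lemma~\ref{lem:resolvent} is in the spirit of Matsaev's estimates for Volterra operators \cite{GK70}.

\smallskip
\noindent\textbf{Notation.} Norms are Euclidean or spectral. We write $\sigma_1(X)\ge\sigma_2(X)\ge\cdots$ for singular values, $X^+$ for the pseudoinverse, and $\ln^+t=\max\{\ln t,0\}$. The symbols $\widetilde O$ and $\widetilde\Omega$ hide powers of $\ln d$. All other hidden constants are absolute, and $d$ is assumed larger than an absolute constant.

\section{Problem Setup and Background}

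Let $x^*$ be the minimizer of $f$ and let $f^*=f(x^*)$. We normalize the problem as follows.

\begin{definition}\label{def:class}
The class $\F_{d,\kappa}$ consists of the infinitely differentiable $f:\R^d\to\R$ with $\|x^*\|\le1$ and $f(0)-f^*\le 1$ that satisfy, for all $x,y\in\R^d$,
\[
I\preceq\nabla^2f(x)\preceq\kappa I,\qquad \|\nabla^2f(x)-\nabla^2f(y)\|\le\kappa^{3/2}\|x-y\|.
\]
\end{definition}

The goal is to find $\hat x$ with $f(\hat x)-f^*\le1/4$. We use the memory model of \cite{WS19,MSSV22} with a stronger oracle.

\begin{definition}\label{def:method}
A deterministic method with $M$ bits and $T$ calls has states $s_t\in\{0,1\}^M$, with $s_0$ fixed. At time $t=1,\dots,T$ it chooses $(x_t,p_t)=\varphi_t(s_{t-1})\in\R^d\times\R^d$ and sets
\[
s_t=\psi_t\big(s_{t-1},\,f(x_t),\,\nabla f(x_t),\,\nabla^2f(x_t)p_t\big).
\]
Its output is a function $\hat x=x_{T+1}$ of $s_T$. The maps $\varphi_t,\psi_t$ are arbitrary Borel maps. In a randomized method, all maps may also depend on a random seed that is independent of $f$ and is stored for free.
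\end{definition}

We count the output as query number $T+1$. A method that stores $\tau$ vectors with $b$-bit entries has $M=\tau bd$. Definition~\ref{def:method} thus covers finite-precision implementations of L-BFGS, LG-BFGS, nonlinear conjugate gradients, Newton-CG and sketched Newton methods.

Two upper bounds serve as benchmarks. The accelerated method needs $O(\sqrt\kappa)$ calls, and $O(d\ln(d\kappa))$ bits suffice for it because it tolerates polynomially small errors \cite{DGN14}. Every $f\in\F_{d,\kappa}$ is $2\kappa$-Lipschitz on the unit ball, so the version of Vaidya's method in \cite{BZJ23b} needs $O(d\ln(d\kappa))$ calls and $O(d^2\ln(d\kappa))$ bits. For polynomial $\kappa$, a lower bound well above $d$ must therefore make use of the memory constraint.

It helps to see why the nonsmooth proofs do not carry over. Their wall is $\|Gx\|_\infty$ for a random matrix $G$, and each call reveals one row of $G$. After smoothing, a method can store a point at which many rows tie. The Hessian there supplies products with a matrix that is well conditioned on its range, and projecting onto $\ker G$ becomes cheap. A smooth wall has to remain hard when products with its Hessian are available.

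\section{The Hard Instances}\label{sec:instance}

Our functions have two components. The first is a quadratic wall whose kernel is large but expensive to reach. The second is a chain that reveals its next link only at points close to that kernel.

\smallskip
\noindent\textbf{The wall.} Set
\begin{equation}\label{eq:JmK}
J=\lceil(512\ln d)^2\rceil,\qquad m=8\Big\lfloor\frac d{16J}\Big\rfloor,\qquad K=16\sqrt{d/m}.
\end{equation}
Then $d/4\le Jm\le d/2$ and $K\le32\sqrt J$. Given a parameter $q\in[2,d]$, let $\lambda=q^{-2}$ and $\delta_\ell=\lambda^{\ell/J}$ for $\ell=1,\dots,J$. Let $G\in\R^{d\times Jm}$ have independent $\mathcal N(0,1/d)$ entries, and define
\begin{equation}\label{eq:wall}
A=GDG^\top,\qquad D=\diag(\delta_1I_m,\dots,\delta_JI_m).
\end{equation}
Let $P$ be the orthogonal projector onto $\ker G^\top=\ker A$, which has dimension at least $d/2$. The nonzero spectrum of $A$ is spread over all scales from about $q^{-2}$ to about $1$. A Chebyshev filter produces one approximate null vector with $\widetilde O(q)$ products. Proposition~\ref{prop:wall} will show that this price has to be paid again for each new one.

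\smallskip
\noindent\textbf{The chain.} Let $\chi$ be the convolution of $t\mapsto\max\{t,1\}$ with a fixed even $C^\infty$ probability density supported in $[-\frac12,\frac12]$. Then $\chi$ is convex, $\chi(t)\ge\max\{t,1\}$, $\chi(t)=1$ for $t\le\frac12$, and $\chi(t)=t$ for $t\ge\frac32$. The function $S(a,b)=b\,\chi(a/b)$ is a smoothed maximum of $a\ge0$ and $b>0$.

Take an integer $N\ge32$, a weight $\Lambda\ge1$ and a matrix $V=[v_1,\dots,v_N]\in\R^{d\times N}$. Put $v_{N+1}=0$, $a_j=v_j-v_{j+1}$, $\mu=1/(16N^2)$ and $\beta=1/(16N^3)$. Define
\begin{align}
\omega(x)&=\tfrac1{16}+\beta\|x\|^2+\Lambda\,x^\top Ax,\label{eq:omega}\\
f_{A,V}(x)&=\frac\mu2\|x\|^2+\frac{N\Lambda}2x^\top Ax-\ip{v_1}x+\frac12\sum_{j=1}^NS\big(\ip{a_j}x^2,\ \omega(x)\big).\label{eq:f}
\end{align}
Link $j$ is invisible at $x$ unless $\ip{a_j}x^2$ exceeds $\omega(x)/2$. This threshold is large away from the kernel of $A$.

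We call $x$ \emph{$i$-shielded} if $\ip{v_j}x^2\le\omega(x)/8$ for all $j\ge i$. We write $f_i$ for the function obtained from \eqref{eq:f} by replacing each summand with $j\ge i$ by $\omega(x)$. It depends only on $A$ and $v_1,\dots,v_i$. Finally, we call $(G,V)$ \emph{admissible} if
\begin{equation}\label{eq:admissible}
\|G\|\le2,\qquad\|V\|\le2,\qquad V^\top PV\succeq I/8 .
\end{equation}

\begin{proposition}\label{prop:instance}
There is an absolute constant $C_0$ with the following properties. Let $(G,V)$ be admissible and $f=f_{A,V}$. Put $\rho=3N^{3/2}$ and $\tilde f(x)=f(\rho x)/(\mu\rho^2)$.
\begin{enumerate}
\item[(a)] If $\kappa\ge C_0N^3\Lambda$, then $\tilde f\in\F_{d,\kappa}$.
\item[(b)] At an $i$-shielded point, $f$ and $f_i$ have the same value, gradient and Hessian.
\item[(c)] If $x$ is $i$-shielded and $i\le N/8$, then $\tilde f(x/\rho)-\tilde f^*\ge1/3$.
\item[(d)] For all $x$, we have $\frac12\nabla^2f(0)\preceq\nabla^2f(x)\preceq C_0N^2\,\nabla^2f(0)$.
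\end{enumerate}
\end{proposition}

\noindent A method for $\tilde f$ becomes a method for $f$ after rescaling its queries and responses, so from now on we work with $f$. By Proposition~\ref{prop:instance}, a successful method has to get past $N/8$ links.

\section{Lower Bounds}

We first bound the number of approximate null vectors that adaptive products with $A$ can produce. No memory constraint is involved at this stage.

\begin{proposition}\label{prop:wall}
Fix $h>0$ and a deterministic procedure that makes $Q\le m/4$ adaptive queries $w\mapsto Aw$. With probability at least $1-2Je^{-mh/4}$ over $G$, either $\|G\|>2$ or the following holds. For every $j$ and every $X\in\R^{d\times j}$ whose columns lie in the span of the queries,
\begin{equation}\label{eq:det}
\det(X^\top X)\le(K^4q^2)^j\,e^{10h+6Q/q}\,\det(X^\top AX).
\end{equation}
\end{proposition}

\noindent Inequality \eqref{eq:det} says that the span of the queries has at most $10h+6Q/q$ dimensions on which the Rayleigh quotient of $A$ is below $1/(eK^4q^2)$. The term $6Q/q$ matches Chebyshev filtering up to logarithms. The term $10h$ measures luck, and each lucky dimension costs a factor $e^{-\Omega(m)}$ in probability. The proof expresses the transcript through the resolvent of a nilpotent $Q\times Q$ matrix. Every minor of that resolvent is a polynomial of degree at most $Q$, whatever its size, so one application of Chebyshev's inequality controls all $j$ directions together.

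The failure probability is small enough for a union bound over all memory states. Given $M\ge d$ and $d\le T\le d^2$, we choose
\begin{equation}\label{eq:parameters}
h=\frac{40M\ln d}m,\qquad q=\frac mh=\Theta\Big(\frac{d^2}{M\ln^5d}\Big),\qquad N=\Big\lceil\frac{5000\,T}q\Big\rceil,\qquad\Lambda=128e\,K^4q^2 .
\end{equation}
Note that $q\le d$. We split the times $1,\dots,T+1$ into consecutive \emph{windows} of length $m/8$, the last of which may be shorter.

\begin{definition}\label{def:separated}
A sequence $y_1,\dots,y_j\in\R^d$ is \emph{separated} if, for every $l\le j$,
\[
\dist\big(y_l,\spn\{y_1,\dots,y_{l-1}\}\big)^2>\omega(y_l)/128 .
\]
\end{definition}

\begin{proposition}\label{prop:window}
Suppose that $q\ge2$ in \eqref{eq:parameters}. Fix $V\in\R^{d\times N}$ and a deterministic method with $M$ bits and $T$ calls. With probability at least $1-d^{-8M}$ over $G$, either $\|G\|>2$ or, in the run on $f_{A,V}$, no window contains a separated subsequence of more than $12h$ query points. Moreover, $12h$ times the number of windows is less than $N/16$.
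\end{proposition}

\noindent It remains to choose $V$ so that each new link requires a new separated query. Against a deterministic method, we choose each link nearly orthogonal to the earlier separated queries. The chain then depends on $A$ and may leak information about it. We limit the leak by keeping the chain in a fixed subspace of dimension $2N$, where it can be described with $O(N^2\ln d)$ bits. This allows $N$ to be almost $\sqrt M$.

\begin{theorem}\label{thm:det}
Let $M\ge d$, and let $T$ be an integer with
\begin{equation}\label{eq:Tdet}
d\le T\le\frac1{\ln^7d}\min\Big\{\Big(\frac{\kappa d^2}M\Big)^{1/3},\ \frac{d^2}{\sqrt M}\Big\}.
\end{equation}
For every deterministic method with $M$ bits and $T$ calls, there is $f\in\F_{d,\kappa}$ on which its output satisfies $f(\hat x)-f^*\ge1/3$.
\end{theorem}

\noindent Against a randomized method, we draw the chain at random. It has to be shorter, because a stored subspace has some correlation with every random link.

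\begin{theorem}\label{thm:rand}
Let $M\ge d$, and let $T$ be an integer with
\begin{equation}\label{eq:Trand}
d\le T\le\frac1{\ln^7d}\min\Big\{\Big(\frac{\kappa d^2}M\Big)^{1/3},\ \Big(\frac{d^2}M\Big)^{4/3}\Big\}.
\end{equation}
For every randomized method with $M$ bits and $T$ calls, there is $f\in\F_{d,\kappa}$ on which its output satisfies $f(\hat x)-f^*\ge1/3$ with probability at least $1-1/d$.
\end{theorem}

\smallskip
\noindent\textbf{Effect of memory size.} Take $\kappa=d^{7/2}$, so that the second term in \eqref{eq:Tdet} is the smaller one. A deterministic method that stores $\tau\le d^{1-\delta}$ vectors of polylogarithmic precision, for a fixed $\delta>0$, needs
\begin{equation}\label{eq:tau}
\widetilde\Omega\big(d\sqrt{d/\tau}\,\big)
\end{equation}
calls, while $\widetilde O(d)$ calls suffice with $\widetilde O(d)$ vectors. In particular, a deterministic method that makes $\widetilde O(d)$ calls must have $\widetilde\Omega(d^2)$ bits. This memory bound is tight up to logarithmic factors.

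\smallskip
\noindent\textbf{Effect of conditioning.} Take $M=d^{1+o(1)}$ and $\kappa=d^{2+\epsilon}$ for a fixed $\epsilon\in(0,1]$. By Theorem~\ref{thm:rand}, even randomized methods need $d^{1+\epsilon/3-o(1)}$ calls. For $\kappa\le d^{2+o(1)}$, the accelerated method needs only $d^{1+o(1)}$. Nearly linear memory therefore permits nearly linear complexity exactly when acceleration already provides it.

\begin{remark}\label{rem:scope}
The theorems are global. They bound the time needed to get near the solution, and they do not rule out superlinear convergence afterwards. They also measure memory in bits, since an unrestricted real register could encode an entire matrix.
\end{remark}

\section{Discussion}

We now relate the bounds to specific methods and to the nonsmooth theory.

\smallskip
\noindent\textbf{L-BFGS and LG-BFGS.} Both methods are deterministic, so \eqref{eq:tau} applies to their finite-precision implementations. It applies equally to every deterministic variant that changes the line search, the selection of pairs or the aggregation rule. Calls made by a line search or a greedy selection are counted. The local theory of \cite{GMK23} starts from a point with $\|\nabla f\|_{(\nabla^2f)^{-1}}=O(1/(d\kappa))$. In our theorems, strong convexity gives $\|\nabla f(\hat x)\|_{\nabla^2f(\hat x)^{-1}}\ge\sqrt{2/(3\kappa)}$, so after $T$ calls the method has not yet reached that region.

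\smallskip
\noindent\textbf{A stored Hessian.} The hard functions are easy for a method that can keep one Hessian. Such a method reads $\nabla^2f(0)$ with $d$ calls and runs the accelerated method in the corresponding metric. By Proposition~\ref{prop:instance}(d), the condition number in that metric is $O(N^2)$, so $O(N)$ further calls suffice. The total is $d+O(N)=O(d)$. Without room for the Hessian, the same functions cost $\Omega(Nq)$ calls. The gap therefore comes from the inability to retain curvature information.

\smallskip
\noindent\textbf{Nonsmooth lower bounds.} Theorem~\ref{thm:rand} recovers the exponents of \cite{MSSV22} for smooth strongly convex functions and a stronger oracle. The bound $d^2/\sqrt M$ in Theorem~\ref{thm:det} exceeds the nonsmooth bound of \cite{BZJ23a} by the factor $(d^2/M)^{1/6}$. The nonsmooth bounds of \cite{MNS26} are larger than ours: $\widetilde\Omega(d^2/\sqrt M)$ for randomized methods and $\widetilde\Omega(\min\{d^{1.6},d^{8/3}/M^{2/3}\})$ for deterministic ones. They rest on an oracle that returns one row of the wall at a time, and they do not apply to $\F_{d,\kappa}$.

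\section{Conclusion}

We showed that smoothness, strong convexity and exact Hessian-vector products do not remove the need for memory in convex minimization. Deterministic methods need nearly quadratic memory to approach the optimal oracle complexity. Methods with nearly linear memory, randomized or not, fall polynomially short of it once $\kappa$ is polynomially larger than $d^2$.

Three questions remain. We do not know the exact exponents beyond the threshold. Our randomized bound stops at $M\approx d^{5/4}$. Finally, our instances are not quadratic, and recent algorithms for explicitly given linear systems \cite{LNY25,Kel26} suggest that quadratics may behave differently.

\appendix

\section{Proof of Proposition 1}

In this proof, $C$ denotes an absolute constant that may change from line to line. Put $B=\beta I+\Lambda A$ and $z_j=\ip{a_j}x$. Admissibility gives $\|A\|\le4$ and $\|[a_1,\dots,a_N]\|\le4$.

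\smallskip
\noindent\emph{Convexity.} The function $S$ is the perspective of $\chi$, so it is jointly convex. With $t=a/b$, its partial derivatives are $\chi'(t)\ge0$ and $\chi(t)-t\chi'(t)$. The second is nonincreasing for $t\ge0$ and vanishes for $t\ge3/2$, so it is also nonnegative. Thus $S$ is nondecreasing in both arguments, and each summand in \eqref{eq:f} is convex in $x$. Since $\omega\ge1/16$, each summand is also $C^\infty$. Hence
\begin{equation}\label{eq:lowerH}
\nabla^2f(x)\succeq\mu I+N\Lambda A=\tfrac12\nabla^2f(0).
\end{equation}
The equality holds because every summand equals $\omega$ near the origin and $N\beta=\mu$.

\smallskip
\noindent\emph{Derivative bounds.} The $j$-th summand equals $\Psi(z_j,w)$, where $w=(\frac14,B^{1/2}x)$ and $\Psi(z,w)=\|w\|^2\chi(z^2/\|w\|^2)$. For $k=2,3$, we claim that the $k$-th derivative of $\Psi$ in a direction $(z',w')$ has absolute value at most
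\begin{equation}\label{eq:Psi}
C\,\|w\|^{2-k}\,(|z'|+\|w'\|)^k .
\end{equation}
Where $z^2>\frac32\|w\|^2$ we have $\Psi=z^2$, and the claim is clear. Elsewhere, we use that $\Psi$ is homogeneous of degree two and invariant under rotations of $w$. This reduces the claim to $w,w'\in\R^2$ with $\|w\|=1$ and $|z|\le2$, where it follows from compactness.

We now sum \eqref{eq:Psi} over $j$ and use $\|w\|\ge1/4$. For $k=2$ we obtain
\begin{equation}\label{eq:upperH}
\nabla^2f(x)\preceq\mu I+N\Lambda A+C(I+NB)\preceq C(I+N\Lambda A).
\end{equation}
Together with \eqref{eq:lowerH}, this proves (d) and gives $\mu I\preceq\nabla^2f\preceq CN\Lambda I$. For $k=3$, the third derivative of $f$ along a unit vector is at most $CN\Lambda^{3/2}$. By polarization, $\nabla^2f$ is $CN\Lambda^{3/2}$-Lipschitz.

\smallskip
\noindent\emph{The minimum.} Let $y=(N,N-1,\dots,1)^\top$ and $\bar x=PV(V^\top PV)^{-1}y$. Then $A\bar x=0$, $V^\top\bar x=y$ and $\|\bar x\|^2\le8\|y\|^2\le8N^3$. At $\bar x$ we have $z_j=1$ for all $j$ and $\omega\le9/16$, so every summand equals $1$. Therefore
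\begin{equation}\label{eq:fstar}
f^*\le f(\bar x)\le\frac N4-N+\frac N2=-\frac N4 .
\end{equation}
For any $x$, we have $\ip{v_1}x=\sum_jz_j$ and $S(a,b)\ge a$. Hence
\[
f(x)\ge\frac\mu2\|x\|^2+\sum_{j=1}^N\Big(\frac{z_j^2}2-z_j\Big)\ge\frac\mu2\|x\|^2-\frac N2 .
\]
With \eqref{eq:fstar}, this gives $\|x^*\|^2\le8N^3\le\rho^2$ and $f^*\ge-N/2$. Also $f(0)=N/32$ and $\mu\rho^2=9N/16$. Thus the minimizer of $\tilde f$ lies in the unit ball, and $\tilde f(0)-\tilde f^*\le17/18$. The Hessian of $\tilde f$ lies between $I$ and $CN^3\Lambda I$, and its Lipschitz constant is at most $CN\Lambda^{3/2}\rho/\mu\le C(N^3\Lambda)^{3/2}$. This proves (a).

\smallskip
\noindent\emph{Shielded points.} If $x$ is $i$-shielded, then $z_j^2\le\omega(x)/2$ for all $j\ge i$. On $(-\infty,\frac12]$ we have $\chi=1$ and $\chi'=\chi''=0$, which proves (b). Writing $\ip{v_1}x=\sum_{j<i}z_j+\ip{v_i}x$ and keeping the $i$-th summand, we get
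\[
f(x)\ge\sum_{j<i}\Big(\frac{z_j^2}2-z_j\Big)-\sqrt{\frac{\omega(x)}8}+\frac{\omega(x)}2\ge-\frac{i-1}2-\frac1{16}.
\]
For $i\le N/8$ this is at least $-N/16$. By \eqref{eq:fstar}, $f(x)-f^*\ge3N/16=\mu\rho^2/3$, which proves (c). \qed

\section{Proof of Proposition 2}

We call a matrix $X$ \emph{$(L,h)$-bounded} if $\sigma_1(X)\cdots\sigma_j(X)\le L^je^h$ for every $j\ge0$. Equivalently, $\sum_i\ln^+(\sigma_i(X)/L)\le h$. The product $\sigma_1(X)\cdots\sigma_j(X)$ is the largest factor by which $X$ expands $j$-dimensional volumes. Hence the product of an $(L,h)$-bounded matrix and an $(L',h')$-bounded matrix is $(LL',h+h')$-bounded. The proof uses three lemmas.

\begin{lemma}\label{lem:innovation}
Let $W=[w_1,\dots,w_Q]$ be orthonormal queries chosen adaptively by a deterministic procedure, and let $U=G^\top W$. On an enlarged probability space,
\begin{equation}\label{eq:innovation}
U=\Gamma+DUE,
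\end{equation}
where $\Gamma\in\R^{Jm\times Q}$ has independent $\mathcal N(0,1/d)$ entries and $E\in\R^{Q\times Q}$ is a random strictly upper triangular matrix.
\end{lemma}

\begin{proof}
Let $u_t=G^\top w_t$, so that $Aw_t=GDu_t$. Let $\xi_1,\dots,\xi_Q\sim\mathcal N(0,I_{Jm}/d)$ be independent of each other and of $G$. Let $\mathcal G_t$ be the $\sigma$-field generated by $u_s$, $GDu_s$ and $\xi_s$ for $s\le t$. Let $\Pi'_t$ and $\Pi_t$ be the orthogonal projectors onto $\spn\{w_s:s\le t\}$ and $\spn\{Du_s:s\le t\}$, respectively.

Given $\mathcal G_t$, the matrices $\Pi'_tG$ and $G\Pi_t$ are known, and $(I-\Pi'_t)G(I-\Pi_t)$ has the law of the same compression of an independent copy of $G$. This is the usual Gaussian conditioning (see, e.g., \cite{BM11}). It follows by induction over the observations $u_1,GDu_1,u_2,\dots$. Each one reveals an orthogonal projection of the remaining Gaussian block, the projection is determined by the past, and the complementary part is independent of it.

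The unit vector $w_t$ is $\mathcal G_{t-1}$-measurable and orthogonal to the earlier queries. Given $\mathcal G_{t-1}$, the vector $(I-\Pi_{t-1})u_t$ therefore has law $\mathcal N(0,(I-\Pi_{t-1})/d)$. It follows that
\[
g_t=(I-\Pi_{t-1})u_t+\Pi_{t-1}\xi_t
\]
has law $\mathcal N(0,I/d)$ and is independent of $\mathcal G_{t-1}$. It is also $\mathcal G_t$-measurable, so $g_1,\dots,g_Q$ are independent. Finally, $u_t-g_t$ lies in the range of $\Pi_{t-1}$, so $u_t=g_t+\sum_{s<t}E_{st}Du_s$ for some coefficients $E_{st}$. Take $\Gamma=[g_1,\dots,g_Q]$.
\end{proof}

\begin{lemma}\label{lem:gaussian}
Let $Q\le m/4$, and let $\Gamma\in\R^{m\times Q}$ have independent $\mathcal N(0,1/d)$ entries. Then $\Gamma^+$ is $(K/2,h)$-bounded with probability at least $1-2e^{-mh/4}$.
\end{lemma}

\begin{proof}
Put $p=m/8$ and $\Sigma=(d\,\Gamma^\top\Gamma)^{-1}$. Let $\theta_1\ge\dots\ge\theta_Q$ be the eigenvalues of $\Sigma$. We use the chi-squared moments
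\[
\E(\chi_k^2)^p=k(k+2)\cdots(k+2p-2),\qquad \E(\chi_k^2)^{-p}=\frac1{(k-2)(k-4)\cdots(k-2p)}\quad(k>2p).
\]
Fix $j\le Q$, and let $H\in\R^{Q\times j}$ be an independent standard Gaussian matrix. If $\Phi$ holds the top $j$ orthonormal eigenvectors of $\Sigma$, then
\[
\det(H^\top\Sigma H)\ge\theta_1\cdots\theta_j\,\det(\Phi^\top H)^2 .
\]
Given $\Gamma$, the factor $\det(\Phi^\top H)^2$ is distributed as a product of independent variables $\chi_1^2,\dots,\chi_j^2$. Its $p$-th moment is at least $(p!)^j\ge(p/e)^{jp}$.

On the other hand, the law of $\Sigma$ is invariant under rotations. Hence $\det(H^\top\Sigma H)$ is distributed as $\det(H^\top H)$ times an independent copy of a $j\times j$ principal minor of $\Sigma$. By Hadamard's inequality, $\E\det(H^\top H)^p\le(Q+2p)^{jp}\le(4p)^{jp}$. By Jacobi's identity for complementary minors and Gram--Schmidt on the columns of $\sqrt d\,\Gamma$, the reciprocal of the minor is distributed as a product of independent variables $\chi^2_{m-Q+1},\dots,\chi^2_{m-Q+j}$. The $p$-th moment of the minor is thus at most $(m-Q-2p)^{-jp}\le(2/m)^{jp}$. Combining these bounds gives
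\[
\E(\theta_1\cdots\theta_j)^p\le(8e/m)^{jp}.
\]

Since $\sigma_i(\Gamma^+)^2/(K/2)^2=m\theta_i/64$, the variable $Y=\sum_i\ln^+\big(\sigma_i(\Gamma^+)/(K/2)\big)$ satisfies
\[
\E e^{2pY}=\E\max_{0\le j\le Q}\prod_{i\le j}\Big(\frac{m\theta_i}{64}\Big)^p\le\sum_{j\ge0}\Big(\frac e8\Big)^{jp}\le2 .
\]
Markov's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:resolvent}
Let $E\in\R^{Q\times Q}$ be strictly upper triangular and let $R(\delta)=(I-\delta E)^{-1}$. Let $K\ge1$, $q\ge2$ and $\lambda=q^{-2}$. Suppose that for every $\delta\in[\lambda,1]$ there is $\delta'\in[(1-\frac1{8K})\delta,\ \delta]$ such that $R(\delta')$ is $(K,h)$-bounded. Then $I-\lambda E$ is $(2K,\,4h+3Q/q)$-bounded.
\end{lemma}

\begin{proof}
\emph{Step 1: $R(\delta)$ is $(2K,4h)$-bounded for all $\delta\in[\lambda,1]$.} Put $R'=R(\delta')$ and $\eta=1-\delta'/\delta\le1/(8K)$. Since $(I-\eta R')(I-\delta'E)=(\delta'/\delta)(I-\delta E)$, we have
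\begin{equation}\label{eq:resolvent}
R(\delta)=(\delta'/\delta)\,R'(I-\eta R')^{-1}.
\end{equation}
Split the singular value decomposition of $R'$ as $R'=R_0+R_1$, where $R_1$ carries the singular values larger than $2K$. For complex $z$ with $|z|\le1/(4K)$, we have $\|(I-zR_0)^{-1}\|\le2$. On this disc, define
\[
F(z)=(I-zR_0)^{-1}(I-zR')=I-z(I-zR_0)^{-1}R_1 .
\]
Weyl's inequality gives $\sigma_i(F(z))\le1+\sigma_i(R_1)/(2K)\le\max\{1,\sigma_i(R')/K\}$. Thus $F(z)$ is $(1,h)$-bounded, and in particular $\ln|\det F(z)|\le h$.

The matrix $R'$ is triangular with unit diagonal, so $\det F(z)=(1-z)^Q/\det(I-zR_0)$ has no zeros in the disc. Hence $h-\ln|\det F(z)|$ is a nonnegative harmonic function there, with value $h$ at the origin. By Harnack's inequality, it is at most $3h$ on the concentric disc of half the radius. In particular, $\ln|\det F(\eta)|\ge-2h$, and
\[
\sum_i\ln^+\sigma_i(F(\eta)^{-1})=\sum_i\ln^+\sigma_i(F(\eta))-\ln|\det F(\eta)|\le3h .
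\]
So $(I-\eta R')^{-1}=F(\eta)^{-1}(I-\eta R_0)^{-1}$ is $(2,3h)$-bounded. The claim follows from \eqref{eq:resolvent}.

\smallskip
\noindent\emph{Step 2: extrapolation to $\delta=0$.} Let $Z(\delta)=(I-\lambda E)R(\delta)$. For $\delta\in[\lambda,1]$,
\[
Z(\delta)=\frac\lambda\delta\,I+\Big(1-\frac\lambda\delta\Big)R(\delta).
\]
This is a convex combination, so $\sigma_i(Z(\delta))\le\max\{1,\sigma_i(R(\delta))\}$. By Step~1, $Z(\delta)$ is $(2K,4h)$-bounded.

Fix $j\le Q$, and let $\Phi_1,\Phi_2\in\R^{Q\times j}$ hold the top $j$ left and right singular vectors of $Z(0)=I-\lambda E$. Since $\det(I-\delta E)=1$, the Schur complement formula gives
\[
\pi(\delta):=\det\big(\Phi_1^\top Z(\delta)\Phi_2\big)=\det\begin{pmatrix}I-\delta E&\Phi_2\\-\Phi_1^\top(I-\lambda E)&0\end{pmatrix}.
\]
Only $Q$ rows of the last matrix depend on $\delta$, and they do so affinely. Hence $\pi$ is a polynomial of degree at most $Q$, and $|\pi|\le(2K)^je^{4h}$ on $[\lambda,1]$. The extremal property of the Chebyshev polynomials now yields
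\[
\prod_{i\le j}\sigma_i(I-\lambda E)=|\pi(0)|\le\Big(\frac{q+1}{q-1}\Big)^Q\max_{[\lambda,1]}|\pi|\le(2K)^j\,e^{4h+3Q/q}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wall}]
We may assume that the queries are orthonormal. To see this, apply Gram--Schmidt and replace any redundant query by a new orthogonal direction. The original responses can still be computed, and the span can only grow.

Apply Lemma~\ref{lem:innovation}, and split $U$ and $\Gamma$ into $J$ blocks $U_\ell,\Gamma_\ell$ of $m$ rows each. Equation \eqref{eq:innovation} reads $U_\ell(I-\delta_\ell E)=\Gamma_\ell$. Each $\Gamma_\ell$ has full column rank almost surely, so
\begin{equation}\label{eq:RU}
R(\delta_\ell)=\Gamma_\ell^+U_\ell .
\end{equation}
By Lemma~\ref{lem:gaussian}, all the matrices $\Gamma_\ell^+$ are $(K/2,h)$-bounded with probability at least $1-2Je^{-mh/4}$. Assume this and $\|G\|\le2$. Then $\|U_\ell\|\le2$, and every $R(\delta_\ell)$ is $(K,h)$-bounded by \eqref{eq:RU}.

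Each $\delta\in[\lambda,1]$ has a node $\delta_\ell\le\delta$ with
\[
\frac{\delta_\ell}\delta\ge\lambda^{1/J}\ge1-\frac{2\ln d}J\ge1-\frac1{256\sqrt J}\ge1-\frac1{8K},
\]
where we used $q\le d$ and \eqref{eq:JmK}. Lemma~\ref{lem:resolvent} therefore applies, and $(I-\lambda E)\Gamma_J^+$ is $(K^2,\,5h+3Q/q)$-bounded.

Now write $X=WY$ with $Y\in\R^{Q\times j}$. Since $\delta_J=\lambda$, equation \eqref{eq:RU} gives $Y=(I-\lambda E)\Gamma_J^+\,(U_JY)$. Comparing $j$-dimensional volumes,
\[
\det(X^\top X)=\det(Y^\top Y)\le K^{4j}e^{10h+6Q/q}\det\big((U_JY)^\top U_JY\big).
\]
Finally, $X^\top AX=\sum_\ell\delta_\ell(U_\ell Y)^\top U_\ell Y\succeq q^{-2}(U_JY)^\top U_JY$. This proves \eqref{eq:det}.
\end{proof}

\section{Proof of Proposition 3}

Once $V$ is fixed, the value $f_{A,V}(x)$, the gradient $\nabla f_{A,V}(x)$ and the product $\nabla^2f_{A,V}(x)p$ can all be computed from $x$, $p$, $Ax$ and $Ap$. This follows by differentiating \eqref{eq:f}.

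Fix a window and a state $s\in\{0,1\}^M$, and run the method through that window starting from $s$. This defines a deterministic procedure that makes at most $m/4$ products with $A$ and has no other access to $G$. All query points of the window are among the vectors that it multiplies by $A$. There are at most $(T+1)2^M$ such procedures, and $e^{-mh/4}=d^{-10M}$. By Proposition~\ref{prop:wall} and a union bound, except with probability
\[
2J(T+1)2^Md^{-10M}\le d^{-8M},
\]
either $\|G\|>2$ or \eqref{eq:det} holds for all of these procedures. In the second case it holds in every window of the actual run, whichever state the method has reached at the start of that window.

Let the columns $y_1,\dots,y_j$ of $X$ be a separated subsequence of the query points in one window. By Definition~\ref{def:separated}, we have $\det(X^\top X)>0$. Moreover, by \eqref{eq:omega}, Hadamard's inequality and the choice of $\Lambda$,
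\[
\det(X^\top X)\ge\prod_{l=1}^j\frac{\omega(y_l)}{128}\ge\Big(\frac\Lambda{128}\Big)^j\prod_{l=1}^jy_l^\top Ay_l\ge(eK^4q^2)^j\det(X^\top AX).
\]
Comparing with \eqref{eq:det} gives $j\le10h+3m/(2q)\le12h$.

Since $m\le T$, there are at most $\lceil8(T+1)/m\rceil\le24T/m$ windows. Multiplying by $12h$ gives $288T/q$, which is less than $N/16$. \qed

\section{Proof of Theorem 1}

We use the following standard fact \cite{DS01}. If $H\in\R^{n\times k}$ has independent $\mathcal N(0,1/d)$ entries and $k\le n$, then with probability at least $1-2e^{-d/800}$ all its singular values lie in
\begin{equation}\label{eq:DS}
\Big[\sqrt{n/d}-\sqrt{k/d}-\tfrac1{20},\ \ \sqrt{n/d}+\sqrt{k/d}+\tfrac1{20}\Big].
\end{equation}
In particular, $\|G\|\le2$ with this probability.

\smallskip
\noindent\emph{Parameters.} Condition \eqref{eq:Tdet} implies $M\le d^2/\ln^{14}d$ and $T\le d^2$, so $2\le q\le d\le T$. Hence $N\ge5000$ and $N=O(T/q)$. Since $K^4=O(\ln^4d)$,
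\begin{equation}\label{eq:kappa}
N^3\Lambda=O\Big(\frac{T^3\ln^4d}q\Big)=O\Big(\frac{T^3M\ln^9d}{d^2}\Big)=O\Big(\frac\kappa{\ln^{12}d}\Big).
\end{equation}
Thus the hypothesis of Proposition~\ref{prop:instance}(a) holds. The second term in \eqref{eq:Tdet} gives $N=O(\sqrt M/\ln^2d)$. Therefore $N^2\le M$ and $2N\le d/400$.

\smallskip
\noindent\emph{Choice of the wall.} Let $\mathcal E$ be the span of the first $2N$ coordinate vectors, and let $\varepsilon=1/(23N^{3/2})$. Take an $\varepsilon$-net $\mathcal S$ of the unit sphere of $\mathcal E$ with $|\mathcal S|\le(3/\varepsilon)^{2N}$. The number of matrices $V$ with columns in $\mathcal S$ is at most $(69N^{3/2})^{2N^2}\le d^{4M}$.

By rotation invariance of $G$, the law of $\min\{\|Pv\|:v\in\mathcal E,\ \|v\|=1\}$ is unchanged if $\mathcal E$ is replaced by the range of an independent Gaussian matrix $H\in\R^{d\times2N}$. The minimum is then at least $\sigma_{2N}(PH)/\|H\|$. By \eqref{eq:DS}, this is at least $(1/\sqrt2-0.1)/1.1>1/2$, except with probability $4e^{-d/800}$.

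By Proposition~\ref{prop:window} and a union bound over $V$, we can therefore fix $G$ such that:
\begin{enumerate}
\item[(i)] $\|G\|\le2$, and $\|Pv\|\ge\|v\|/2$ for all $v\in\mathcal E$;
\item[(ii)] for every $V$ with columns in $\mathcal S$, no window of the run on $f_{A,V}$ contains a separated subsequence of more than $12h$ query points.
\end{enumerate}

\smallskip
\noindent\emph{Choice of the chain.} We construct orthonormal vectors $b_1,\dots,b_N\in\mathcal E$, and we always let $v_j\in\mathcal S$ be a point within distance $\varepsilon$ of $b_j$. Start with $i=1$, $\mathcal Z=\{0\}$ and any unit vector $b_1\in\mathcal E$. Process each query point $x_t$ as follows.
\begin{enumerate}
\item If $\dist(x_t,\mathcal Z)^2>\omega(x_t)/128$, call $x_t$ a \emph{trigger}. Replace $\mathcal Z$ by $\mathcal Z+\spn\{x_t\}$, increase $i$ by one, and choose a unit vector $b_i\in\mathcal E$ orthogonal to $\mathcal Z$ and to $b_1,\dots,b_{i-1}$.
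\item Answer the query using $f_i$.
\end{enumerate}
Stop after $x_{T+1}$ or after $\lceil N/16\rceil$ triggers, whichever comes first. Throughout, $i\le\lceil N/16\rceil+1\le N/8$. Choose the remaining $b_j$ one at a time, orthogonal to the final $\mathcal Z$ and to their predecessors. Every choice is possible because it imposes fewer than $2N$ linear conditions.

We have $\|V-[b_1,\dots,b_N]\|\le\sqrt N\varepsilon\le1/23$, so the singular values of $V$ lie in $[22/23,24/23]$. The columns of $V$ lie in $\mathcal E$, so (i) shows that $(G,V)$ is admissible.

\smallskip
\noindent\emph{Consistency.} Consider a query point $x_t$, and take $i$ and $\mathcal Z$ as they are after step~1. Then $\dist(x_t,\mathcal Z)^2\le\omega(x_t)/128$, and every $b_j$ with $j\ge i$ is orthogonal to $\mathcal Z$. Since $\varepsilon^2\le\beta/32$ and $\beta\|x_t\|^2\le\omega(x_t)$, for all $j\ge i$ we get
\[
|\ip{v_j}{x_t}|\le\dist(x_t,\mathcal Z)+\varepsilon\|x_t\|\le\sqrt{\frac{\omega(x_t)}{128}}+\sqrt{\frac{\omega(x_t)}{32}}\le\sqrt{\frac{\omega(x_t)}8}.
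\]
Thus $x_t$ is $i$-shielded. By Proposition~\ref{prop:instance}(b), the constructed run agrees with the run on $f_{A,V}$ until it stops.

The triggers in any one window form a separated sequence. By (ii) and the last assertion of Proposition~\ref{prop:window}, there are fewer than $N/16$ triggers in total. The construction therefore reaches the output $x_{T+1}$, which is $i$-shielded for some $i\le N/8$. Parts (a) and (c) of Proposition~\ref{prop:instance} complete the proof. \qed

\section{Proof of Theorem 2}

\noindent\emph{Parameters.} Condition \eqref{eq:Trand} implies $d^2/M\ge d^{3/4}$ and $T\le d^{4/3}$. Thus $2\le q\le d\le T$, and \eqref{eq:kappa} holds as before. The second term in \eqref{eq:Trand} gives $T=O(q^{4/3}/\ln^{1/3}d)$, and hence $N^3\le q$. Put $n_0=\lfloor12h\rfloor$. Then $n_0\ge5\ln d$, and
\begin{equation}\label{eq:small}
\frac{10\ln d}d\le\frac{5n_0}d\le\frac{60m}{qd}\le\frac{30}{JN^3}\le\frac\beta{32}.
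\end{equation}

Fix the seed, so that the method is deterministic. Draw $V$ with independent $\mathcal N(0,1/d)$ entries, independently of $G$. By \eqref{eq:DS}, applied to $G$, $V$ and $PV$, the pair $(G,V)$ is admissible except with probability $6e^{-d/800}$. We also apply Proposition~\ref{prop:window} conditionally on $V$. From now on we assume that $(G,V)$ is admissible and that the bound on separated subsequences holds, except when computing probabilities.

\smallskip
\noindent\emph{An auxiliary run.} Start with $i=1$. At each query point $x_t$, if $\ip{v_i}{x_t}^2>\omega(x_t)/8$, call $x_t$ the $i$-th trigger and increase $i$ by one. Then answer the query using $f_i$. Stop after $x_{T+1}$ or after $\lceil N/16\rceil$ triggers, whichever comes first.

For $j\ge2$, let $\mathcal X_j$ be the list of query points of this run up to and including the $(j-1)$-th trigger, or all of its query points if that trigger does not occur. Let $\mathcal Z_j$ be the span of the last $n_0$ triggers in $\mathcal X_j$, or of all of them if there are fewer. Put $\mathcal Z_1=\{0\}$. Both $\mathcal X_j$ and $\mathcal Z_j$ are determined by $G,v_1,\dots,v_{j-1}$, so they are independent of $v_j$.

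We use the Gaussian tail bound $\Pr(|g|>\sqrt{10\ln d})\le2d^{-5}$ and the bound $\Pr(\chi^2_n\ge5n)\le e^{-n}$ from \cite{LM00}. Together with \eqref{eq:small}, they show that, except with probability $2N(T+1)d^{-5}+Ne^{-n_0}$, the following hold for all $j\le N$:
\begin{align}
\ip{v_j}x^2&\le\beta\|x\|^2/32\le\omega(x)/32&&\text{for all }x\in\mathcal X_j\ \ (j\ge2),\label{eq:hidden}\\
\ip{v_j}y^2&\le\beta\|y\|^2/32&&\text{for all }y\in\mathcal Z_j.\label{eq:proj}
\end{align}
Assume these bounds as well. The total probability excluded so far is less than $1/d$.

\smallskip
\noindent\emph{Consistency.} Let $i$ be the index after $x_t$ has been processed. If $x_t$ is a trigger, then $x_t\in\mathcal X_j$ for all $j\ge i$. Otherwise, $\ip{v_i}{x_t}^2\le\omega(x_t)/8$ and $x_t\in\mathcal X_j$ for all $j>i$. In both cases, \eqref{eq:hidden} shows that $x_t$ is $i$-shielded. By Proposition~\ref{prop:instance}(b), the auxiliary run agrees with the run on $f_{A,V}$ until it stops.

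\smallskip
\noindent\emph{Counting triggers.} Let $x$ be the $j$-th trigger, and let $y$ be its orthogonal projection onto $\mathcal Z_j$. By \eqref{eq:proj} and $\|v_j\|\le2$,
\[
\sqrt{\frac{\omega(x)}8}<|\ip{v_j}x|\le|\ip{v_j}y|+2\|x-y\|\le\sqrt{\frac{\omega(x)}{32}}+2\dist(x,\mathcal Z_j).
\]
Hence $\dist(x,\mathcal Z_j)^2>\omega(x)/128$. It follows that any $n_0+1$ consecutive triggers form a separated sequence. Since $n_0+1>12h$, Proposition~\ref{prop:window} shows that each window contains at most $12h$ triggers, and that there are fewer than $N/16$ in total. The run therefore reaches the output, which is $i$-shielded for some $i\le N/8$.

We have shown that, for every seed and with probability at least $1-1/d$ over $(G,V)$, the pair $(G,V)$ is admissible and the output has error at least $1/3$ on the function $\tilde f\in\F_{d,\kappa}$ of Proposition~\ref{prop:instance}. By Fubini's theorem, there is an admissible pair for which the error is at least $1/3$ with probability at least $1-1/d$ over the seed. \qed

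\end{document}
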